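# The Computational Threshold of Every Low-Rank Tensor: Instance-Optimal CP and Tucker Estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polynomial-time guarantees for noisy tensor decomposition require every component to have strength at least $\sigma p^{d/4}$, although $\sigma\sqrt p$ suffices statistically. This requirement comes from worst-case examples and says little about a given tensor. We determine the limit of polynomial-time estimation for each individual tensor of bounded rank. The limit is an explicit quantity, the *hidden energy*, defined by a system of matrix inequalities. A single algorithm attains it in nearly linear time, with no incoherence or signal-strength assumption. Under the tensor PCA hypothesis, no polynomial-time estimator does better on a random rotation of the tensor, even if it knows the tensor up to that rotation. The two bounds match up to a factor $p^{\varepsilon}$ in the noise level. For CP decomposition this gives a full phase diagram, in which non-orthogonality helps computation. If the loadings have fixed, nonsingular Gram matrices with no zero entry, only the largest component needs to exceed $\sigma p^{d/4}$. All other components are then estimated at the minimax rate down to the statistical threshold.

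## 1. Introduction

We observe an order-$d$ tensor

$$\mathbf Y=\mathbf X+\mathbf Z\in\mathbb R^{p\times\cdots\times p},\qquad d\ge3,\tag{1}$$

where $\mathbf Z$ has i.i.d. $N(0,\sigma^2)$ entries and $\mathbf X$ has low rank. The main example is the Canonical Polyadic (CP) model

$$\mathbf X=\sum_{r=1}^R\lambda_r\,a_{1,r}\circ\cdots\circ a_{d,r},\qquad\|a_{k,r}\|=1.\tag{2}$$

Tang, Chhor, Klopp and Zhang (2025) proved that alternating least squares (ALS), suitably initialized, estimates the loadings at the minimax rate $\sigma\sqrt p/\lambda_{\min}$. For fixed $R$, they assume incoherent loadings and $\lambda_{\min}\gtrsim\sigma p^{d/4}$. They leave open whether polynomial time suffices for weaker signals.

Zhang and Xia (2018) showed that the exponent $d/4$ cannot be improved uniformly over all signals. Their result does not identify which signals are hard. Three questions remain.

> *1. For a given tensor, what error can be reached in polynomial time?*

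A low-rank tensor typically has directions of very different strengths. Its smallest singular value does not record how these directions interact.

> *2. Can one algorithm reach this error for all tensors at once?*

The best order in which to learn the directions depends on the unknown tensor.

> *3. Is non-orthogonality an obstacle to computation?*

Existing analyses treat coherence as an error term that must be kept small.

### 1.1. Our Contributions

**The polynomial-time limit of each tensor.** We define a deterministic quantity $\mathcal E_\gamma(\mathbf X)$, the hidden energy at level $\gamma$. With $\gamma\approx\sigma^2p$, the best squared error available in polynomial time is of order $\gamma+\mathcal E_\gamma(\mathbf X)$ (Theorems 1 and 2). The lower bound is a reduction from rank-one tensor PCA that applies to every tensor of bounded rank.

**An instance-optimal algorithm.** The upper bound is attained by one procedure that needs only $\sigma$ and an upper bound $R$ on the rank. Its running time is $p^d(R\log p)^{O(1)}$, and its guarantee allows $R$ to grow.

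**The phase diagram of CP decomposition.** For fixed loading geometry, an explicit rule identifies the components that can be estimated efficiently (Theorem 3). Theorem 4 gives the threshold as a function of coherence. Table 1 summarizes these results.

| Component | Earlier sufficient strength | Threshold in this paper |
|---|---|---|
| Orthogonal to all the others | $p^{d/4}$ | $p^{d/4}$ |
| Orthogonal to the recovered components in exactly $j$ modes | $p^{d/4}$ | $p^{\max(j,2)/4}$ |
| Inner product $\xi$ with a strong component in each mode | $p^{d/4}$ | $\sqrt p\,\min(\xi^{-1},p^{1/4})^{d-2}$ |

*Table 1. Signal strength needed for polynomial-time estimation when $\sigma=1$, up to factors $p^{\varepsilon}$.*

### 1.2. Related Literature

The rank-one model is due to Richard and Montanari (2014). Evidence for its threshold $p^{d/4}$ includes sum-of-squares bounds (Hopkins et al., 2017), low-degree bounds (Kunisky, Wein and Bandeira, 2019; Fu and Sohn, 2026), and reductions from hypergraphic planted clique (Zhang and Xia, 2018; Brennan and Bresler, 2020). Guarantees for higher CP rank include Anandkumar, Ge and Janzamin (2014), Auddy and Yuan (2023), and Tang et al. (2025). These assume orthogonal or incoherent loadings, and they constrain the weakest component to be recovered. Rossetti and Reeves (2025) study the purely statistical limits of finite-rank models.

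Our matrix inequalities are modeled on the state evolution of approximate message passing (Lesieur et al., 2017; Kadmon and Ganguli, 2018). The idea that learned directions can expose new ones is the staircase, or leap, phenomenon of Abbe, Boix-Adserà and Misiakiewicz (2023). Tabanelli et al. (2025) observed a related effect when a spiked matrix and a spiked tensor share factors.

Our proofs borrow three tools:

- Gaussian cloning (Brennan, Bresler and Huleihel, 2018);
- partial traces (Hopkins et al., 2016);
- sequential conditioning (Bolthausen, 2014; Bayati and Montanari, 2011).

Bresler and Harbuzova (2026) give other reductions between tensor PCA problems of different orders. We know of no earlier matching upper and lower bounds that cover each bounded-rank tensor individually.

### 1.3. Organization

Section 2 defines the hidden energy. Section 3 gives the algorithm and the two general bounds. Section 4 treats CP decomposition, and Section 5 discusses limitations. Appendices A–D contain the proofs.

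## 2. Preliminaries, Notation, and Objectives

For tensors, $\|\cdot\|$ is the Frobenius norm. For matrices it is the spectral norm. We write $P_W$ for the orthogonal projector onto $W$ and $\preceq$ for the positive semidefinite order. The mode-$k$ unfolding of $\mathbf X$ is $\mathcal M_k(\mathbf X)$, and its column space is $\mathcal U_k$.

We say that $\mathbf X$ has *rank at most $R$* if $\dim\mathcal U_k\le R\le p$ for every $k$. This covers both Tucker and CP models. The order $d$ is fixed. In statements where $R$ and other parameters are fixed, the constants in $\lesssim$ may depend on them.

From $\mathbf Y$ one can generate $B$ independent copies of (1) with noise variance $B\sigma^2$. To do so, stack $\mathbf Y$ with $B-1$ fresh noise tensors, apply an orthogonal $B\times B$ matrix with constant first column, and rescale. We call this *cloning*.

For positive semidefinite operators $Q_l$ on $\mathcal U_l$, put

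$$M_k(Q)=\mathcal M_k(\mathbf X)\Big(\bigotimes_{l\ne k}Q_l\Big)\mathcal M_k(\mathbf X)^\top .$$

This is nondecreasing in each $Q_l$.

**Definition.** A *$\gamma$-barrier* for $\mathbf X$ consists of orthogonal decompositions $\mathcal U_k=K_k\oplus H_k$ and operators $Q_k=P_{K_k}+Q_k^H$ such that, for all $k$,

$$p^{-1/2}P_{H_k}\preceq Q_k^H\preceq P_{H_k},\qquad P_{H_k}M_k(Q)P_{H_k}\preceq\gamma\,Q_k^H.\tag{3}$$

Its *hidden part* is $\Pi\mathbf X=\mathbf X-\mathbf X\times_{k=1}^dP_{K_k}$. The *hidden energy* $\mathcal E_\gamma(\mathbf X)$ is the supremum of $\|\Pi\mathbf X\|^2$ over all $\gamma$-barriers.

The choice $K_k=\mathcal U_k$ is always a barrier, and $\mathcal E_\gamma$ is nondecreasing in $\gamma$.

**Remark 1 (Interpretation).** Think of $K_k$ as known and $H_k$ as hidden. The operator $Q_k^H$ records squared correlations with the hidden directions. Contracting $\mathbf Y$ against such partial knowledge produces new squared correlations of about $M_k(Q)/(\sigma^2p)$. With $\gamma\approx\sigma^2p$, condition (3) says that this brings no improvement.

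The floor $p^{-1/2}$ accounts for spectral methods, which act as though this much correlation were free. For a rank-one tensor with $Q_k=p^{-1/2}$, condition (3) reads $\lambda^2\lesssim\sigma^2p^{d/2}$, the familiar threshold.

Our objective is to show that $\mathcal E_\gamma$ governs polynomial-time estimation of every $\mathbf X$.

## 3. Tensor Estimation – General Low-Rank Case

### 3.1. Algorithm: Probe Expansion

The algorithm grows a subspace $W_k\subset\mathbb R^p$ in each mode. For a large constant $C=C(d)$, set

$$n=\lceil C(R+\log p)\rceil,\qquad L=\lceil CR\log p\rceil,$$
$$m=n(1+2^{d-1}L),\qquad\tau=4m^{d-1},\qquad B=1+d\,2^dnL.$$

Clone $\mathbf Y$ into $B$ copies.

Let $A$ be an unfolding of $\mathbf X$ restricted to given subspaces, and let $A^{(b)}$ be the same map formed from copy $b$. For a subspace $E$ of its domain, $\operatorname{Sketch}(A,E)$ returns the span of $n$ vectors

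$$y=A^{(b)}g+\sigma\sqrt{B(\tau-\|g\|^2)_+}\;\zeta .$$

Each vector uses a fresh copy $b$, a fresh $g\sim N(0,P_E)$, and a fresh standard Gaussian vector $\zeta$ in the output space. The last term only equalizes the noise variances.

**Algorithm 1 (Probe expansion).**

1. Let each $W_k$ be the span of $n$ standard Gaussian vectors.
2. Repeat $L$ times, making all updates in a round simultaneously. For each $k$ and each $S\subset[d]\setminus\{k\}$, let $A_S$ be the mode-$k$ unfolding restricted to
$$E_S=\bigotimes_{l\in S}\mathbb R^p\otimes\bigotimes_{l\notin S\cup\{k\}}W_l .$$
   - If $S=\emptyset$, add $\operatorname{Sketch}(A_S,E_S)$ to $W_k$.
   - Otherwise, compute $F=\operatorname{Sketch}(A_S^\top,W_k)$ and add $\operatorname{Sketch}(A_S,F)$ to $W_k$.
3. Return $\hat{\mathbf X}$, the projection of the last copy onto $W_1\otimes\cdots\otimes W_d$.

Throughout, $\dim W_k\le m$. The running time is $p^d(R\log p)^{O(1)}$.

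### 3.2. Theory of Probe Expansion

**Theorem 1 (Upper Bound).** *There is $C_1=C_1(d)$ such that the following holds for all $p\ge C_1$. Let $\mathbf X$ be any tensor of rank at most $R$, and put $\gamma=\sigma^2p(R\log p)^{C_1}$. With probability at least $1-p^{-10}$,*

$$\|\hat{\mathbf X}-\mathbf X\|^2\le\gamma+2d\,\mathcal E_\gamma(\mathbf X).$$

### 3.3. Computational Lower Bound

We work in the usual real-arithmetic model, with Gaussian sampling and polynomial-size advice. Let $D$ be the smallest odd integer with $D\ge d$.

**Hypothesis (Tensor PCA).** Fix $\eta>0$. Let $\mathbf G$ be an order-$D$ tensor of dimension $P$ with i.i.d. $N(0,1)$ entries, and let $v$ be uniform on $\{\pm1\}^P$. Consider testing $\mathbf G$ against $P^{-D/4-\eta}v^{\circ D}+\mathbf G$. No polynomial-time test has, along a subsequence, type I error tending to zero and power bounded away from zero.

This is the standard conjecture for the rank-one problem. The tests that we construct have superpolynomially small type I error. Brennan and Bresler (2020) derive hardness for such tests from a hypergraphic planted clique conjecture.

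**Theorem 2 (Lower Bound).** *Assume the Hypothesis, and fix $R$ and $\varepsilon>0$. Suppose that $\mathbf X=\mathbf X_p$ has rank at most $R$ and has a $\sigma^2p^{1-\varepsilon}$-barrier with $\|\Pi\mathbf X\|^2\ge\sigma^2p$. Apply independent Haar rotations in the $d$ modes to obtain $\mathbf X^O$, and let $\Pi$ denote the correspondingly rotated projector.*

*Then every polynomial-time estimator $\hat{\mathbf X}$ based on $\mathbf X^O+\mathbf Z$ satisfies*

$$|\langle\Pi\hat{\mathbf X},\Pi\mathbf X^O\rangle|\le o_{\mathbb P}(1)\,\|\Pi\hat{\mathbf X}\|\,\|\Pi\mathbf X\|,$$

*and hence*

$$\|\hat{\mathbf X}-\mathbf X^O\|^2\ge(1-o_{\mathbb P}(1))\,\|\Pi\mathbf X\|^2 .$$

*The estimator may depend on $\mathbf X$.*

Rotations preserve the weights and all inner products between loadings. They hide only the orientation of $\mathbf X$.

### 3.4. Overall Theory

**Corollary 1 (Instance Optimality).** *Assume the Hypothesis, and fix $R$ and $\varepsilon>0$. Suppose that some polynomial-time estimator has squared error at most $e_p$ on $\mathbf X^O$ at noise level $\sigma p^{\varepsilon}$, with probability bounded away from zero. Then Algorithm 1, at noise level $\sigma$, has squared error $O(e_p+\sigma^2p^{1+2\varepsilon})$ on every rotation of $\mathbf X$, with probability at least $1-p^{-10}$.*

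*Proof.* At noise level $\sigma p^{\varepsilon}$, Theorem 2 gives $\mathcal E_{\sigma^2p^{1+\varepsilon}}(\mathbf X)\lesssim e_p+\sigma^2p^{1+2\varepsilon}$. Now apply Theorem 1. ∎

For fixed $R$, least squares has squared error $O(\sigma^2p)$ for every $\mathbf X$. The hidden energy is therefore the price of polynomial running time.

## 4. Tensor Decomposition – CP Case

In this section $\sigma=1$ and $R$ is fixed. We assume that $|\lambda_r|\le p^{C}$. We also assume that each loading matrix $[a_{k,1},\dots,a_{k,R}]$ has smallest singular value at least a known constant $c_0>0$. Coherence need not be small.

Call a sequence of models (2) **easy** if a polynomial-time estimator achieves, with probability tending to one and after a common relabeling,

$$\|\hat{\mathbf X}-\mathbf X\|^2\lesssim p,\qquad\min_{\pm}\|\hat a_{k,r}\pm a_{k,r}\|\lesssim\frac{\sqrt p}{|\lambda_r|}\quad\text{for all }k,r .$$

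These are the minimax rates. Call it **hard** if no polynomial-time estimator recovers all the loadings of $\mathbf X^O$ consistently.

For $\mathcal K\subset[R]$, let

$$j(r,\mathcal K)=\#\{k:\ a_{k,r}\perp a_{k,t}\text{ for all }t\in\mathcal K\}.$$

Suppose that $|\lambda_r|=p^{\beta_r}$. Start from $\mathcal K=\emptyset$, and repeatedly add any $r$ with $\beta_r>j(r,\mathcal K)/4$. Denote the final set by $\mathcal K^*$.

**Theorem 3 (Phase Diagram).** *Suppose that the Gram matrices of the loadings do not depend on $p$, that $\beta_r>1/2$, and that $4\beta_r\notin\{3,\dots,d\}$ for all $r$.*

1. *If $\mathcal K^*=[R]$, the model is easy.*
2. *Otherwise, Algorithm 1 has squared error $O(\sum_{r\notin\mathcal K^*}\lambda_r^2)$. Under the Hypothesis, this order is optimal in polynomial time, and the model is hard.*

**Remark 2 (Orthogonality is the worst case).** For orthogonal loadings, $\mathcal K^*=\{r:\beta_r>d/4\}$. If no two loadings in a mode are orthogonal, the model is easy as soon as $\max_r\beta_r>d/4$. The other components may then have strength $p^{1/2+\varepsilon}$, so they face no statistical–computational gap.

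The next result allows the coherence to vary with $p$.

**Theorem 4 (Coherence Lowers the Threshold).** *Fix $\varepsilon>0$ and $R\ge2$. Suppose that $|\lambda_1|\ge p^{d/4+\varepsilon}$. For $\xi\in[0,1]$, put*

$$\lambda_*=\sqrt p\,\max(\xi,p^{-1/4})^{-(d-2)} .$$

1. *If $|a_{k,1}^\top a_{k,r}|\ge\xi$ and $|\lambda_r|\ge p^{\varepsilon}\lambda_*$ for all $k$ and $r\ge2$, the model is easy.*
2. *If $|a_{k,1}^\top a_{k,r}|\le\xi$ and $p^{1/2+\varepsilon}\le|\lambda_r|\le p^{-\varepsilon}\lambda_*$ for all $k$ and $r\ge2$, the model is hard under the Hypothesis.*

Thus the threshold starts to fall at $\xi=p^{-1/4}$. It reaches the statistical threshold when $\xi$ is of constant order.

## 5. Discussion

The exponent $d/4$ is the extreme case of a family of thresholds, all described by (3). In the CP model, which threshold applies depends on the inner products between loadings, and nonzero inner products give an algorithm more to work with.

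The results have several limitations. The lower bound is conditional and requires fixed rank. The upper bound allows growing rank, but we have not optimized its polynomial dependence on $R$. The bounds leave a factor $p^{\varepsilon}$ in the noise level, and we assume equal dimensions and Gaussian noise of known variance. It remains open whether ALS, without sample splitting, attains the same thresholds.

## Appendix A. Proof of Theorem 1

Take $\sigma=1$. Let $\psi(x)=x/(1+x)$. This function is operator monotone, and $\psi(x)\ge\frac12\min(x,1)$. Put

$$\Lambda=10B\tau n,\qquad\Lambda_1=\Lambda m^{d-1},\qquad\gamma_0=2^{d+2}\Lambda_1p .$$

Both $\Lambda$ and $\Lambda_1$ are $(R\log p)^{O(1)}$. We work on the event that Lemma 2 of Appendix D holds for every sketch. A union bound shows that its complement has probability at most $p^{-11}$.

Let $O_k^t$ be the operator $P_{\mathcal U_k}P_{W_k}P_{\mathcal U_k}$ on $\mathcal U_k$ after $t$ rounds. It is nondecreasing in $t$ and bounded by $I$.

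### A.1. Find a round with little progress

Standard Gaussian singular value bounds and Lemma 3 give $O_k^0\succeq cI/p$, except with probability $p^{-11}$. Hence $\sum_k\log\det O_k^t$ increases by at most $dR\log(p/c)$ in total. By the choice of $L$, it increases by at most $\log2$ in some round $t$. Write $O_k=O_k^t$ and $O_k'=O_k^{t+1}$. Then

$$O_k\preceq O_k'\preceq2O_k\qquad\text{for all }k.\tag{4}$$

### A.2. Bound the signal collected in that round

Fix $k$. For each $S$, put $M_S=A_SA_S^\top$. Let $T_S$ be the signal matrix, as defined in Lemma 2, of the sketch that is added to $W_k$. Then $T_\emptyset=M_\emptyset$.

Now let $s=|S|\ge1$. Let $V$ be the span of the eigenvectors of $M_S$ with eigenvalue at least

$$e_0=3\Lambda_1p^{(s+1)/2}.$$

If $V\ne\{0\}$, let $\mu>0$ be the largest number with $\mu P_V\preceq O_k$.

The sketch $F$ has signal matrix $A_S^\top O_kA_S\succeq\mu A_S^\top P_VA_S$. Its output space has dimension at most $p^sm^{d-1}$. Lemma 3, applied on the row space of $A_S$, gives

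$$T_S=A_SP_FA_S^\top\succeq A_S\,\psi\Big(\frac{\mu A_S^\top P_VA_S}{\Lambda_1p^s}\Big)A_S^\top\succeq\psi\Big(\frac{\mu e_0}{\Lambda_1p^s}\Big)P_VM_S.\tag{5}$$

Applying Lemma 3 to the second sketch gives

$$O_k'\succeq\psi\Big(\frac{e_0}{\Lambda p}\,\psi\Big(\frac{\mu e_0}{\Lambda_1p^s}\Big)\Big)P_V\succeq\tfrac14\min(1,9\mu)\,P_V .$$

By (4) and the maximality of $\mu$, we have $2\mu\ge\frac14\min(1,9\mu)$. This forces $\mu\ge1/8$. Substituting in (5) yields $T_S\succeq\frac18p^{-s/2}P_VM_S$.

The remaining eigenvalues of $M_S$ are below $e_0$. So for every $S$, including the cases $S=\emptyset$ and $V=\{0\}$,

$$p^{-|S|/2}M_S\preceq8T_S+3\Lambda_1\sqrt p\,I.\tag{6}$$

Define $\tilde Q_l=(1-p^{-1/2})O_l+p^{-1/2}I$, and put $M=M_k(\tilde Q)$. Expanding the tensor product gives $M\preceq\sum_Sp^{-|S|/2}M_S$. Let $T=\sum_ST_S/(2^{d-1}\Lambda p)$. By (6), and by Lemma 3 applied to all $2^{d-1}$ sketches together,

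$$M/\gamma_0\preceq T+p^{-1/2}I,\qquad O_k'\succeq\psi(T).\tag{7}$$

Since $\psi(T+aI)\preceq\psi(T)+aI$ for $a\ge0$, (4) and (7) imply

$$\psi(M/\gamma_0)\preceq O_k'+p^{-1/2}I\preceq4\tilde Q_k.\tag{8}$$

### A.3. Construct a barrier

Let $K_k$ be the span of the eigenvectors of $M$ with eigenvalue at least $\gamma_0$. Let $H_k$ be its orthogonal complement in $\mathcal U_k$, and put $Q_k^H=P_{H_k}\tilde Q_kP_{H_k}$. The first condition in (3) holds. By (8),

$$P_{K_k}\preceq8\tilde Q_k,\qquad P_{H_k}MP_{H_k}\preceq8\gamma_0Q_k^H.\tag{9}$$

Moreover,

$$Q_k^H\preceq2\tilde Q_k+2P_{K_k}\tilde Q_kP_{K_k}\preceq18\tilde Q_k .$$

Thus $Q_k=P_{K_k}+Q_k^H\preceq26\tilde Q_k$ for all $k$, and $M_k(Q)\preceq26^{d-1}M$. We have constructed a barrier at level $8\cdot26^{d-1}\gamma_0$. This level is at most $\gamma$ when $C_1$ is large, so $\|\Pi\mathbf X\|^2\le\mathcal E_\gamma(\mathbf X)$.

### A.4. Bound the error

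By (7), $I-O_k'\preceq(I+T)^{-1}$, and therefore $\operatorname{tr}[(I-O_k')M]\le2R\gamma_0$. The first inequality in (9) gives $M_k(P_K)\preceq8^{d-1}M$. The subspaces only grow, so the final $W_k$ satisfies

$$\big\|\mathbf X\times_kP_{W_k^\perp}\times_{l\ne k}P_{K_l}\big\|^2\le\operatorname{tr}[(I-O_k')M_k(P_K)]\le8^dR\gamma_0 .$$

Also $\|\mathbf X-\mathbf X\times_{l\ne k}P_{K_l}\|\le\|\Pi\mathbf X\|$. Consequently,

$$\|\mathbf X-\mathbf X\times_{k=1}^dP_{W_k}\|^2\le\sum_k\|\mathbf X\times_kP_{W_k^\perp}\|^2\le2d\,8^dR\gamma_0+2d\,\mathcal E_\gamma(\mathbf X).$$

The noise in the last copy is independent of the $W_k$. Its projection has squared norm $O(Bm^d)$, except with probability $p^{-11}$. Enlarging $C_1$ completes the proof. ∎

## Appendix B. Proof of Theorem 2

Take $\sigma=1$. Decreasing $\varepsilon$ preserves the barrier, so we may assume that $T=(1-\varepsilon)/\varepsilon$ is a positive integer. Put $\gamma=p^{1-\varepsilon}$ and $\delta_t=p^{-t\varepsilon/2}$. Then $\delta_T=p^{-(1-\varepsilon)/2}$.

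Use the eigenbases and notation of Lemma 1. After rotation, the basis vectors $u_{k,\alpha}$ are the columns of a Haar frame $U_k$. Write $\mathbf Y=\mathbf X^O+\mathbf Z$.

The proof has three parts. We reveal part of $\mathbf Y$, show that every remaining block is below the tensor PCA threshold for its order, and generate those blocks from one tensor PCA instance.

### B.1. Reveal finitely many fibers

Let $W_k^0$ be the rotated $K_k$. For $t=0,\dots,T-1$, reveal all the mode-$k$ fibers

$$\mathbf Y\times_{l\ne k}w_l^\top,\qquad w_l\in W_l^t,\quad k\in[d].$$

Let $W_k^{t+1}$ be the span of $W_k^t$ and these fibers. All dimensions are bounded in terms of $d$, $R$ and $\varepsilon$.

Call $W_k^0$ layer $0$, and call $W_k^t\cap(W_k^{t-1})^\perp$ layer $t$. Choose an orthonormal basis of each layer. In layer $0$, use the known columns of $U_k$.

We claim that, with probability $1-o(1)$, every basis vector $w$ in layer $t\le T$ of mode $k$ satisfies

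$$\langle w,u_{k,\alpha}\rangle^2\le\delta_t\,q_{k,\alpha}\qquad\text{for all }\alpha.\tag{10}$$

This is immediate for $t=0$. It is also immediate for known $\alpha$ in later layers, where the inner product is zero.

Assume (10) through layer $t<T$. Each new fiber uses at least one basis vector from layer $t$. Its projection onto $(W_k^t)^\perp$ has the form

$$y=\sum_{\alpha\text{ hidden}}s_\alpha u_{k,\alpha}^\perp+z,\qquad s_\alpha^2\lesssim\delta_t\gamma\,q_{k,\alpha}.\tag{11}$$

Here $u^\perp$ is the projection of $u$ onto $(W_k^t)^\perp$. The bound on $s_\alpha$ follows from (10) and the first part of Lemma 1.

The vectors $z$ for different fibers occupy mutually orthogonal coordinates of $\mathbf Z$. These coordinates are also orthogonal to everything revealed earlier. Given the frames and the past, the $z$ are therefore independent standard Gaussian vectors in $(W_k^t)^\perp$. Since $\gamma=o(p)$, the Gram matrix of the $y$'s is at least $(p/2)I$ with probability $1-o(1)$.

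For distinct hidden $\alpha$ and $\beta$, orthogonality of the frame and (10) give

$$|\langle u_{k,\alpha}^\perp,u_{k,\beta}^\perp\rangle|\lesssim\sqrt{q_{k,\alpha}q_{k,\beta}} .$$

Hence $\langle y,u_{k,\alpha}\rangle^2\lesssim\delta_t\gamma q_{k,\alpha}+\log p$. Every unit vector $w$ in the new layer thus satisfies

$$\langle w,u_{k,\alpha}\rangle^2\lesssim p^{-\varepsilon}\delta_tq_{k,\alpha}+\frac{\log p}{p}=o(\delta_{t+1}q_{k,\alpha}).$$

The last step uses $\delta_{t+1}q_{k,\alpha}\ge p^{-1+\varepsilon/2}$. This proves (10).

### B.2. Describe the remaining blocks

Write $W_k=W_k^T$. Split the tensor space into blocks indexed by a set $S\subset[d]$ and basis vectors $w=(w_l)_{l\notin S}$ with $w_l\in W_l$. Such a block has its modes $k\in S$ in $W_k^\perp$, and its other modes along the $w_l$.

Let $\mathcal N$ be the sum of the following blocks:

- all blocks with $|S|\ge2$;
- all blocks with $|S|=1$ for which some $w_l$ lies in layer $T$.

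Let $\mathcal F$ record the layers, the projections $P_{W_k}U_k$, and the component of $\mathbf Y$ in $\mathcal N^\perp$.

Every revealed mode-$k$ fiber lies in $W_k$. So the Gaussian likelihood of the revealed data depends on the frames only through the $P_{W_k}U_k$. The same holds for the blocks with $S=\emptyset$. Conditionally on $\mathcal F$, we therefore have

$$P_{W_k^\perp}U_k=V_kB_k,$$

where the $V_k$ are independent Haar frames in $W_k^\perp$, and $B_k$ is $\mathcal F$-measurable with $\|B_k\|\le1$. The noise on $\mathcal N$ remains independent and standard Gaussian. Each block in $\mathcal N$ has the form

$$\mathbf C_{S,w}\times_{k\in S}V_k+\text{noise},\tag{12}$$

with an $\mathcal F$-measurable core $\mathbf C_{S,w}$.

On the event (10),

$$\|\mathbf C_{S,w}\|^2\lesssim p^{|S|/2-\varepsilon/2}.\tag{13}$$

For $|S|=1$, the bound in (11) gives $\delta_T\gamma=p^{1/2-\varepsilon/2}$. For $|S|\ge2$, (10) and the second part of Lemma 1 give $\gamma p^{(|S|-2)/2}=p^{|S|/2-\varepsilon}$.

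These blocks contain almost all of the hidden part:

$$\|\Pi\mathbf X^O-P_{\mathcal N}\mathbf X^O\|=o(\|\Pi\mathbf X\|).\tag{14}$$

To see this, note that $\mathcal N$ lies in the range of $\Pi$. Every core entry of $\Pi\mathbf X^O$ has a hidden index. By (10), the projection of $\Pi\mathbf X^O$ onto $\bigotimes_kW_k$ therefore has squared norm $O(\delta_1\|\Pi\mathbf X\|^2)$. By (11), the revealed blocks with $|S|=1$ carry signal energy $O(\gamma)=o(p)$. This proves (14).

### B.3. Generate the blocks from tensor PCA

Take an instance of the Hypothesis with $P=(dR+1)p$ and $\eta=\varepsilon/9$. Sample $\mathcal F$ by simulating B.1 independently of this instance.

From disjoint coordinates of the unknown $v$, designate an auxiliary vector $u\in\{\pm1\}^p$. Designate also vectors $v_{k,\alpha}$ of length $\dim W_k^\perp$, one for each column of $V_k$. Clone the instance a bounded number of times. Each clone has entrywise signal amplitude $\theta\asymp p^{-D/4-\eta}$.

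*Lowering the order.* Restrict two indices to the coordinates of $u$, set them equal, sum, and divide by $\sqrt p$. This lowers the order by two, preserves independent unit noise, and multiplies the amplitude by $\sqrt p$.

Since $D$ is odd, repeating this on one clone produces

$$h=\theta p^{(D-1)/4}u+N(0,I_p).$$

With probability $1-o(1)$,

$$\rho:=\frac{\langle h,u\rangle}{\|h\|}\asymp p^{1/4-\eta}.$$

Contracting an index of another clone with $h/\|h\|$ lowers its order by one and multiplies its amplitude by $\rho$.

Let $S$ have size $j\ge1$. Using traces and at most one such contraction, a single clone yields the tensors

$$\theta_j\bigotimes_{k\in S}v_{k,\alpha_k}+\text{noise},\qquad\theta_j\gtrsim p^{-j/4-2\eta},\tag{15}$$

for all tuples $(\alpha_k)_{k\in S}$. Different tuples use disjoint entries, so their noises are independent.

*Producing the cores.* Let $\Gamma_k$ be the Gram matrix of the $v_{k,\alpha}$. With probability $1-o(1)$, $\Gamma_k\succeq(p/2)I$. Choose a Haar isometry $J_k$ onto $W_k^\perp$, and set

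$$V_k=J_k[v_{k,\alpha}]_\alpha\,\Gamma_k^{-1/2}.$$

This is a Haar frame, independent of $v$ and $h$.

Apply the $J_k$ to (15). The signal in (12) is a linear combination of the resulting signals. By (13), its coefficient vector has norm

$$\lesssim p^{j/4-\varepsilon/4}\cdot p^{-j/2}\cdot p^{j/4+2\eta}=o(1).$$

Form this combination, and add independent noise to bring the variance to one. The result is exactly (12). Use a separate clone for each block.

The coefficients depend on the unknown $\Gamma_k$ and $\rho$. The matrices $\Gamma_k$ have bounded size and integer entries in $[-p,p]$, so we can enumerate them in polynomial time. We enumerate $\rho$ on a grid of mesh $p^{-d}$ in $[1,\sqrt p]$. At the best guess the mean is wrong by $o(1)$ in norm, which changes the law by $o(1)$ in total variation. We discard any guess whose coefficient vector has norm greater than one.

### B.4. Construct the test

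For each guess, generate two versions of all the blocks in $\mathcal N$, using separate clones and the same $J_k$. Combine the first version with $\mathcal F$ to form an input, and run the estimator on it. Call the second version $\mathbf Y'$. Reject the null if, for some guess,

$$|\langle P_{\mathcal N}\hat{\mathbf X},\mathbf Y'\rangle|>p^{1/4}\|P_{\mathcal N}\hat{\mathbf X}\| .$$

Under the null, $\mathbf Y'$ is standard Gaussian on $\mathcal N$ and independent of $\hat{\mathbf X}$. The type I error is at most $\operatorname{poly}(p)\,e^{-\sqrt p/2}$.

Under the alternative, consider the best guess. Up to $o(1)$ in total variation, the input has the law of $\mathbf X^O+\mathbf Z$, and $\mathbf Y'$ equals $P_{\mathcal N}\mathbf X^O$ plus independent noise.

Suppose that the first conclusion of the theorem fails. Then for some $\delta>0$, along a subsequence and with probability at least $\delta$,

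$$|\langle\Pi\hat{\mathbf X},\Pi\mathbf X^O\rangle|>\delta\|\Pi\hat{\mathbf X}\|\,\|\Pi\mathbf X\| .$$

By (14) and $\|\Pi\mathbf X\|^2\ge p$, this implies

$$|\langle P_{\mathcal N}\hat{\mathbf X},\mathbf X^O\rangle|>\tfrac\delta2\sqrt p\,\|P_{\mathcal N}\hat{\mathbf X}\| .$$

The test then has power at least $\delta-o(1)$, contradicting the Hypothesis.

The error bound follows from $\|\hat{\mathbf X}-\mathbf X^O\|\ge\|\Pi\hat{\mathbf X}-\Pi\mathbf X^O\|$. ∎

## Appendix C. Proofs of Theorems 3 and 4

Let $b_{k,r}$ be the dual basis to the $a_{k,r}$ in $\mathcal U_k$. Then $\|b_{k,r}\|\le1/c_0$.

### C.1. Which components a barrier can hide

Consider any $\gamma$-barrier with $\gamma=p(\log p)^{O(1)}$. Let $|S|\ge2$ and $k\in S$. Lemma 1 bounds each core entry of $\mathbf X\times_kP_{H_k}\times_{l\notin S}P_{K_l}$, so this tensor has squared norm $O(\gamma p^{(|S|-2)/2})$. Contracting it with $b_{k',r}$ in another mode $k'\in S$ isolates component $r$. Hence

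$$\lambda_r^2\,\|P_{H_k}a_{k,r}\|^2\prod_{l\notin S}\|P_{K_l}a_{l,r}\|^2\lesssim\gamma\,p^{(|S|-2)/2}.\tag{16}$$

In the setting of Theorem 3, we claim that

$$\lambda_r^2\|P_{H_k}a_{k,r}\|^2\lesssim\gamma\qquad\text{for all }k\text{ and all }r\in\mathcal K^*.\tag{17}$$

Argue in the order in which components are added. Suppose that $r$ is added to $\mathcal K$. Choose $S$ of size $\max(j(r,\mathcal K),2)$ containing the modes counted by $j(r,\mathcal K)$.

For $l\notin S$, the vector $a_{l,r}$ has a fixed nonzero inner product with some $a_{l,t}$, $t\in\mathcal K$. By induction, $a_{l,t}$ is within $o(1)$ of $K_l$. So $\|P_{K_l}a_{l,r}\|\gtrsim1$.

Since $\beta_r>|S|/4$, (16) gives $\|P_{H_k}a_{k,r}\|=o(1)$ for $k\in S$. Now $\|P_{K_l}a_{l,r}\|\gtrsim1$ in every mode. Applying (16) with sets of size two proves (17).

It follows that $\mathcal E_\gamma\lesssim\gamma+\sum_{r\notin\mathcal K^*}\lambda_r^2$. With Theorem 1, this proves the upper bound in Theorem 3(2).

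If $\mathcal K^*=[R]$, every loading is within $o(1)$ of $K_k$. The loadings are well conditioned, so $K_k=\mathcal U_k$ and $\mathcal E_\gamma=0$.

The same conclusion holds in Theorem 4(1). If $\xi\le p^{-1/4}$, use (16) with $S=[d]$ for every $r$. Otherwise, the argument for (17) gives

$$\|P_{H_l}a_{l,1}\|\lesssim\sqrt\gamma/|\lambda_1|=o(p^{-1/4}).$$

Thus $\|P_{K_l}a_{l,r}\|\ge\xi/2$ for all $l$ and $r$. Now (16) with $|S|=2$ gives $\|P_{H_k}a_{k,r}\|=o(1)$.

### C.2. Reach the minimax rate

Suppose that $\mathcal E_\gamma=0$ for these levels $\gamma$. Clone $\mathbf Y$ into three copies.

On the first copy, Theorem 1 gives error $o(\lambda_{\min})$. The nonzero singular values of each unfolding of $\mathbf X$ are $\gtrsim\lambda_{\min}$. So the leading $R$ left singular vectors $\hat U_k$ of the unfolded estimate span $\mathcal U_k$ up to angle $o(1)$.

On the second copy, contract all modes except $k$ with the $\hat U_l$. Let $\tilde U_k$ contain the leading $R$ left singular vectors of the result. The contracted noise is a $p\times R^{d-1}$ matrix of norm $O(\sqrt p)$. Therefore

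$$\|P_{\tilde U_k^\perp}\mathcal M_k(\mathbf X\times_{l\ne k}\hat U_l^\top)\|\lesssim\sqrt p .$$

Each $\hat U_l^\top$ is nearly an isometry on $\mathcal U_l$, so $\|P_{\tilde U_k^\perp}\mathcal M_k(\mathbf X)\|\lesssim\sqrt p$. Projecting the third copy onto the $\tilde U_k$ gives an estimate with error $O(\sqrt p)$.

The core of this estimate has bounded dimension. Search a polynomial-size grid for its best rank-$R$ CP fit, among loading matrices with smallest singular value at least $c_0/2$. The projection of $\mathbf X$ is feasible up to the grid error. We obtain

$$\hat{\mathbf X}=\sum_t\hat\lambda_t\,\hat a_{1,t}\circ\cdots\circ\hat a_{d,t},\qquad\|\hat{\mathbf X}-\mathbf X\|\lesssim\sqrt p .$$

Contract both tensors with $b_{1,r}$. For some coefficients $c_t$,

$$\Big\|\sum_tc_t\,\hat a_{2,t}\circ\cdots\circ\hat a_{d,t}-\lambda_r\,a_{2,r}\circ\cdots\circ a_{d,r}\Big\|\lesssim\sqrt p .$$

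The singular values of the mode-2 unfolding of the sum are comparable to the ordered $|c_t|$. The sum is within $O(\sqrt p)$ of a rank-one tensor, so all but one of the $c_t$ are $O(\sqrt p)$. The remaining term estimates $a_{2,r},\dots,a_{d,r}$ with error $O(\sqrt p/|\lambda_r|)$.

Contracting with $b_{2,r}$ instead handles mode 1. Mode 3 shows that both arguments select the same index $t$, and that different $r$ select different $t$. This proves Theorems 3(1) and 4(1).

### C.3. Construct barriers in the hard cases

For $\mathcal K\subset[R]$ and $q\in[p^{-1/2},1]$, take $K_k=\operatorname{span}\{a_{k,t}:t\in\mathcal K\}$ and $Q_k^H=qP_{H_k}$. Then

$$\|P_{H_k}M_k(Q)P_{H_k}\|\le R\sum_{r\notin\mathcal K}\lambda_r^2\prod_{l\ne k}a_{l,r}^\top Q_la_{l,r}.\tag{18}$$

For Theorem 3(2), take $\mathcal K=\mathcal K^*$ and $q=p^{-1/2}$. Each $r\notin\mathcal K^*$ has $\beta_r<j/4$, where $j=j(r,\mathcal K^*)$. Its product in (18) is at most $p^{-(j-1)/2}$. So (18) is at most $p^{1-\varepsilon'}q$ for some $\varepsilon'>0$.

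For Theorem 4(2), take $\mathcal K=\{1\}$ and $q=\max(\xi^2,p^{-1/2})$. Each product is at most $(2q)^{d-1}$. So (18) is $O(p^{1-2\varepsilon}q)$.

In both cases we have a barrier at a level allowed in Theorem 2. Contracting $\Pi\mathbf X$ with the $b_{1,r}$ shows that

$$\|\Pi\mathbf X\|^2\gtrsim\sum_{r\notin\mathcal K}\lambda_r^2\gg p .$$

Theorem 2 gives the lower bound on the error.

Finally,

$$\|\Pi\mathbf X\|^2=\sum_{r\notin\mathcal K}\lambda_r\langle a_{1,r}\circ\cdots\circ a_{d,r},\Pi\mathbf X\rangle .$$

So some component has correlation bounded away from zero with $\Pi\mathbf X$. Given consistent estimates of all loadings, output one estimated component at random. With probability at least $1/R-o(1)$, this output violates the first conclusion of Theorem 2. Hence both models are hard. ∎

## Appendix D. Lemmas

**Lemma 1.** *Given a $\gamma$-barrier, choose orthonormal eigenbases $u_{k,\alpha}$ of the $Q_k$ adapted to $K_k\oplus H_k$, with eigenvalues $q_{k,\alpha}$. Call an index known or hidden according as its vector lies in $K_k$ or $H_k$. Let $c$ be the entry of $\mathbf X$ at $(\alpha_1,\dots,\alpha_d)$ in these bases, and put $q_l=q_{l,\alpha_l}$.*

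1. *If $\alpha_k$ is hidden, then $c^2\prod_{l\ne k}q_l\le\gamma q_k$.*
2. *If $|S|\ge2$ and $\alpha_k$ is hidden for all $k\in S$, then $c^2\prod_{l\notin S}q_l\le\gamma p^{(|S|-2)/2}$.*

*Proof.* The left side of part 1 is one of the nonnegative terms in $u_{k,\alpha_k}^\top M_k(Q)u_{k,\alpha_k}$, so (3) applies. For part 2, choose $k\in S$ with the smallest $q_k$. Then $q_k/\prod_{l\in S\setminus\{k\}}q_l\le p^{(|S|-2)/2}$. ∎

**Lemma 2.** *Let $\sigma=1$. Consider a call $\operatorname{Sketch}(A,E)$ in Algorithm 1 with output space of dimension $N$. Let $\mathcal U$ be a subspace of dimension at most $R$ containing the range of $A$. Call $AP_EA^\top$ the signal matrix, and let $Y$ be the matrix of the $n$ output vectors. Conditionally on the past, with probability at least $1-Cne^{-cn}$,*

$$P_{\mathcal U}YY^\top P_{\mathcal U}\succeq AP_EA^\top,\qquad\|P_{\mathcal U^\perp}Y\|^2\le\Lambda N .$$

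*Proof.* Since $\dim E\le m^{d-1}$, all the vectors $g$ satisfy $\|g\|^2\le\tau$ with this probability. On that event, the columns of $Y$ can be coupled to agree with i.i.d. $N(0,AP_EA^\top+B\tau I)$ vectors. Both claims follow from the standard bounds on the extreme singular values of a Gaussian matrix, because $n\ge CR$. ∎

**Lemma 3.** *Suppose that a subspace $W$ contains the columns of matrices $Y_1,\dots,Y_J$ satisfying*

$$P_{\mathcal U}Y_iY_i^\top P_{\mathcal U}\succeq T_i\succeq0,\qquad\|P_{\mathcal U^\perp}Y_i\|^2\le b .$$

*Then, on $\mathcal U$,*

$$P_{\mathcal U}P_WP_{\mathcal U}\succeq\psi\Big(\frac{\sum_iT_i}{Jb}\Big).$$

*Proof.* Put $Y=[Y_1,\dots,Y_J]$, $Y_{\mathcal U}=P_{\mathcal U}Y$ and $G=Y_{\mathcal U}Y_{\mathcal U}^\top$. For $x\in\mathcal U$ and any vector $c$,

$$\|P_Wx\|^2\ge2\langle x,Yc\rangle-\|Yc\|^2\ge2\langle x,Y_{\mathcal U}c\rangle-\|Y_{\mathcal U}c\|^2-Jb\|c\|^2 .$$

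Taking $c=Y_{\mathcal U}^\top(G+JbI)^{-1}x$ makes the right side equal to $x^\top\psi(G/(Jb))x$. The claim follows from $G\succeq\sum_iT_i$ and the operator monotonicity of $\psi$. ∎
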